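\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title[Limits of scalar curvature]{Sharp bounds for limits of scalar curvature on noncollapsed Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm1}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

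\begin{abstract}
Let a noncollapsing sequence of manifolds with Ricci curvature bounded below converge to a space $X$. We describe the weak limits of the scalar curvature. On the regular set the limit depends only on $X$. In particular, total scalar curvature is Gromov--Hausdorff continuous at smooth limits. Where $X$ has cone angle $2\pi\beta$, the limit has a density between $4\pi(1-\beta)$ and $2\pi(\beta^{-1}-\beta)$. These are the values given by the Gauss--Bonnet formula and by the heat kernel, and every value between them occurs. Thus the energy identity conjectured by Naber is false, and these bounds are its sharp replacement.
\end{abstract}

\maketitle

\section{Introduction}

Gradient estimates for the heat equation remain valid on singular spaces with a lower Ricci bound. For the heat kernel $H$, the following estimate has the sharp order.

\begin{thm1}[Huang--Zhang \cite{HZ}]
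On an $RCD^*(0,N)$ space, $|\nabla\ln H(x,y,t)|^2\le C_Nt^{-1}(1+d^2(x,y)/t)$ almost everywhere.
\end{thm1}

Such estimates come from Bochner's formula by discarding the curvature term. On a closed manifold, the scalar curvature $R$ reappears at the next order:
\begin{equation}\label{heat}
\begin{split}
\int|\nabla\ln H(\cdot,y,t)|^2H(\cdot,y,t)&=\frac n{2t}-\frac{R(y)}2+O(t),\\
(4\pi t)^{n/2}H(y,y,t)&=1+\frac{tR(y)}6+O(t^2).
\end{split}
\end{equation}
Heat kernels pass to Gromov--Hausdorff limits. This paper asks whether the next term does too.

Let $(M_j^n,g_j,p_j)$ be complete manifolds without boundary such that
\begin{equation}\label{seq}
\Ric\ge-(n-1),\qquad\vol B_1(p_j)\ge{\rm v}>0,\qquad(M_j,p_j)\to(X,p).
\end{equation}
Put $\mu_j=R_{g_j}\,d\vol$. Let $\beta(x)=\lim_{r\to0}\cH^n(B_r(x))/(\omega_nr^n)$, and let $\cS=\{\beta<1\}$ be the singular set of $X$. Write $Y_\beta$ for the product of $\R^{n-2}$ with the flat cone of angle $2\pi\beta$. Its \emph{axis} is $\R^{n-2}\times\{\text{vertex}\}$.

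\begin{thm1}[Cheeger--Jiang--Naber \cite{CJN}]\label{cjn}
The set $\cS$ is $(n-2)$-rectifiable, and $\cH^{n-2}(\{\beta\le\beta_0\}\cap B_1(p))\le C(n,{\rm v},\beta_0)$ for $\beta_0<1$. At $\cH^{n-2}$-almost every $x\in\cS$, every tangent cone is $Y_{\beta(x)}$.
\end{thm1}

For sectional curvature our question has a positive answer.

\begin{thm1}[Petrunin \cite{Pe}, Lebedeva--Petrunin \cite{LP}]
If the $M_j$ also have a uniform lower sectional curvature bound, then $\mu_j$ converges weakly to a measure that depends only on $X$.
\end{thm1}

Under \eqref{seq} alone, Jiang and Naber \cite{JN} bounded $\Ric$ in $L^q$ for $q<1$. Naber conjectured that the $\mu_j$ have locally bounded mass \cite[Conjecture 2.18]{Na}. Jiang and Liu \cite{JL} proved this for K\"ahler manifolds, and it fails without the volume bound \cite{HaZ,Xu}. Naber also conjectured an \emph{energy identity} \cite[Conjecture 2.20]{Na}. It asserts that on $\cS$ the limit of $\mu_j$ is given by the angle defect. In our normalization, the conjectured density is the first of the two functions
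$$F_-(\beta)=4\pi(1-\beta),\qquad F_+(\beta)=2\pi(\beta^{-1}-\beta).$$

The main result is the following.

\begin{thm}\label{main}
Assume \eqref{seq}. The measures $\mu_j$ have locally uniformly bounded total variation, and each weak limit $\mu$ of a subsequence has the following properties.
\begin{enumerate}
\item[(i)] The restriction $\mu_X$ of $\mu$ to $X\setminus\cS$ depends only on $X$, and not on the approximating manifolds.
\item[(ii)] On $\cS$ we have $\mu=\vartheta\,\cH^{n-2}$, where
$$4\pi(1-\beta)\le\vartheta\le2\pi(\beta^{-1}-\beta)\qquad\cH^{n-2}\text{-almost everywhere.}$$
\end{enumerate}
\end{thm}

The mass bound is needed to state (i) and (ii), and it is proved along the way. The second result shows that (ii) cannot be improved.

\begin{thm}\label{ex}
Let $n\ge3$, $0<\beta<1$ and $F_-(\beta)\le\vartheta\le F_+(\beta)$. There are complete metrics on $\R^n$ with $\Ric\ge-o(1)$ that converge to $Y_\beta$, and whose scalar curvature converges to $\vartheta\,\cH^{n-2}$ on the axis. In particular, the energy identity fails in every dimension $n\ge3$.
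\end{thm}

\begin{rem}
On the cone of angle $2\pi\beta$, one has $\int(H(x,x,t)-\frac1{4\pi t})\,dx=\frac1{12}(\beta^{-1}-\beta)$; see \cite{Ch}. So if the second formula in \eqref{heat} is used to define the scalar curvature of $Y_\beta$, the result is exactly $F_+(\beta)\cH^{n-2}$.
\end{rem}

The first application is a second-order analogue of Colding's volume convergence theorem.

\begin{coro}\label{c1}
If $\cH^{n-2}(\cS)=0$, then $\mu_j\rightharpoonup\mu_X$. If $X$ is a smooth Riemannian manifold, then $\mu_j\rightharpoonup R_X\,d\vol$, so both upper and lower bounds on scalar curvature pass to the limit. If $X$ is also closed, then $\int_{M_j}R\to\int_XR$.
\end{coro}

The second is the Dini estimate that \cite{Na} proposed to deduce from the energy identity.

\begin{coro}\label{c2}
Under \eqref{seq}, $\int_{\cS\cap B_1(p)}(1-\beta)\,d\cH^{n-2}\le C(n,{\rm v})$.
\end{coro}

The proof applies the Gauss--Bonnet formula to the fibres of a harmonic map $v$ to $\R^{n-2}$. This computes $\int RJ$, where $J$ is the Jacobian of $v$. What remains is a \emph{lower} gradient estimate for $v$. Near regular points we show that $J$ is close to $1$ on most of the curvature. Near an axis $J$ can decrease, but no faster than the volume ratio increases. This sharp rate gives the equation $F'+F/\beta=-4\pi$, whose solution with $F(1)=0$ is $F_+$.

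Several tools come from earlier work. Slicing by harmonic maps and transformation theorems are due to Cheeger--Naber \cite{CN}. Stern \cite{St} combined the Bochner and Gauss--Bonnet formulas in dimension three. Cone-splitting estimates that are linear in the pinching come from \cite{JN,CJN}, and the stopping-time arguments are modelled on \cite{NV,CJN}.

\subsection*{Organization of the paper}
Section 2 collects the tools. Section 3 treats the regular set. Section 4 treats the singular set and proves Theorem \ref{ex} and the corollaries.

\section{Preliminaries}

\subsection{A reduction, and conventions}
Let $f>0$ be smooth on $\R$, equal to $\cos(\sqrt{2n}\,t)$ near $0$ and constant outside a compact set. The metrics $dt^2+f^2g_j$ on $\R\times M_j$ are complete and noncollapsed. They have a uniform lower Ricci bound, and $\Ric\ge0$ on a fixed slab $|t|<t_0$. Their scalar curvature measures are $f^{n-2}dt\otimes\mu_j+k(t)\,dt\otimes\vol$, with $k$ bounded and independent of $j$. The singular set of their limit is $\R\times\cS$, with the same densities. Since $\cS$ is rectifiable, the Hausdorff measure of $\R\times\cS$ is $f^{n-2}dt\otimes\cH^{n-2}$.

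So it suffices to prove Theorem \ref{main} \emph{for $n\ge3$, locally on an open set where $\Ric\ge0$}. A large multiple of every ball below lies in such a set. On a single manifold we write $\mu=R\,d\vol\ge0$.

We use the following standard facts \cite{CC1,CC2,AH}.
\begin{itemize}
\item Volumes converge, and almost volume cones are almost metric cones.
\item Almost splitting maps split the limit, and limits have no boundary.
\item Bounded functions with bounded Laplacian are locally uniformly Lipschitz, and they subconverge strongly in $H^1_{\rm loc}$.
\item Harmonic functions on a limit are locally limits of harmonic functions.
\end{itemize}

The letter $r$ denotes the radius of a ball $B$, and $(f)_B$ is the mean of $f$ on $B$. We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on $n$ and on a lower bound for $V(x,r)=\vol B_r(x)/(\omega_nr^n)$. The symbol $\Psi(\e)$ denotes a quantity that tends to $0$ with $\e$; it may change from line to line. Sums over radii are dyadic. The ball $B_r(x)$ is \emph{$\e$-flat} if $V(x,2r)\ge1-\e$. All its sub-balls are then $\Psi(\e)$-flat.

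A \emph{test function} on $B$ is a function $\varphi$ with compact support in $B$ and $\Lip\varphi\le1/r$. Suppose finitely many cutoffs $0\le\chi_i\le1$ satisfy $\Lip\chi_i\le A/r_i$, with $r_1\ge r_2\ge\cdots$. Their \emph{ordered partition} is
$$\varphi_i=\max_{k\le i}\chi_k-\max_{k<i}\chi_k .$$
It satisfies $0\le\varphi_i\le\chi_i$, $\Lip\varphi_i\le2A/r_i$ and $\sum\varphi_i=\max\chi_i$.

\subsection{Splitting maps}
For $z:B\to\R^k$, set
$$(G_z)_{ab}=\ip{\nabla z_a}{\nabla z_b},\qquad(N_z)_{ab}=\ip{\He z_a}{\He z_b}+\Ric(\nabla z_a,\nabla z_b),$$
$$\nu_z=\tr N_z\,d\vol,\qquad\theta(z,B)=r^{2-n}\nu_z(B).$$
The map $z$ is \emph{normalized} on $B$ if $(G_z)_B=I$. Its normalization is $z_B=(G_z)_B^{-1/2}z$. It is an \emph{$\e$-splitting} on $B$ if $r|\Delta z|\le\e$ and $(|G_z-I|)_B\le\e$. In that case Bochner's formula gives $\theta\lesssim\e$ on smaller concentric balls.

We use Dirichlet Green functions only on balls close to cones. There $\Gamma(x,y)\lesssim d(x,y)^{2-n}$ and $\int_B|\nabla\Gamma(x,\cdot)|\lesssim r$. For harmonic $z$ we have $\Delta G_z=2N_z\ge0$. Hence
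\begin{equation}\label{green}
G_z=G^0-2\int_B\Gamma(\cdot,y)N_z(y)\,dy,\qquad\Delta G^0=0,
\end{equation}
and, for Lipschitz $\zeta$ with compact support,
\begin{equation}\label{cacc}
\int\zeta^2\,d\nu_z\le4\int|\nabla\zeta|^2|\nabla z|^2 .
\end{equation}
Suppose that $z$ is harmonic and normalized on $2B$, with $\theta(z,2B)\le1$. The Poincar\'e inequality gives $(|G_z-I|)_{2B}\lesssim\theta(z,2B)^{1/2}$. Then \eqref{green} gives, for $x\in B$ and $0\le s\le r$,
\begin{equation}\label{drift}
|(G_z)_{B_s(x)}-I|\lesssim\theta(z,2B)^{1/2}+\sum_{s\le t\le r}\theta(z,B_t(x)).
\end{equation}
For $s=0$ the left side means $|G_z(x)-I|$.

The next lemma is a form of the transformation theorem of \cite{CN,CJN}.

\begin{lem}\label{trans}
Let $z$ be a smooth $\e$-splitting on an $\e$-flat ball $4B$, with $\e$ small. For every ball $B'\subset3B$, the map $z_{B'}$ is a $\Psi(\e)$-splitting on $B'$. The differential $dz$ has rank $k$ on $3B$. Moreover, let $2B'\subset3B$, let $h=G_{z_{B'}}-I$, and let $\lambda$ be the least eigenvalue of $I+h$. Then
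\begin{equation}\label{neg}
\int_{B'\cap\{|h|>1/4\}}\lambda^{-2}\lesssim\int_{2B'}|h|^2 .
\end{equation}
\end{lem}

\begin{proof}
Fix a small $\e_1$. A harmonic $\e_1$-splitting on the Euclidean unit ball has $|\He z|\lesssim\sqrt{\e_1}$ on the half ball. Now let $\e$ be small enough, and take an $\e_1$-splitting on a $\Psi(\e)$-flat ball $B''$ whose scaled Laplacian is at most $\e$. By compactness, after normalization it has the same properties on $\e_1B''$. It is also a $C\sqrt{\e_1}$-splitting on the concentric balls in between. Iteration gives the first claim.

It follows that the least eigenvalue of $(G_z)_{B_s(x)}$ is at least $c(s/r)^{\Psi(\e)}$. It would be $O(s^2)$ if $dz(x)$ were degenerate.

For $x\in B'$ with $|h(x)|>1/4$, take the largest dyadic $s$, below the radius of $B'$, with $(|h|)_{B_s(x)}>1/10$. This $s$ is much smaller than that radius. By Vitali's lemma, these points are covered by balls on which the mean of $|h|$ is at most $1/10$. Their total volume is $\lesssim\int_{2B'}|h|^2\le\Psi(\e)\vol B'$. Renormalize on each ball and repeat. The balls of generation $i$ have total volume $\lesssim\Psi(\e)^{i-1}\int_{2B'}|h|^2$, and $\lambda\ge2^{-i}$ outside them. Summing gives \eqref{neg}.
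\end{proof}

\subsection{Cone functions}
Let $d=d(x,\cdot)$. The measure $\ell_x=n-\Delta d^2/2$ is nonnegative, and
\begin{equation}\label{ell}
\ell_x(B_s(x))=-\omega_ns^{n+1}\partial_sV(x,s)\quad\text{for almost every }s.
\end{equation}
Let $b=b_{x,r}$ solve $\Delta b=n$ on $B_{8r}(x)$, with boundary values $d^2/2$. Put
$$q(b)=|\He b-g|^2+\Ric(\nabla b,\nabla b),\qquad D(x,r)=V(x,8r)-V(x,16r).$$

\begin{lem}\label{cone}
Scale so that $r=1$, and write $D=D(x,1)$. On $B_4(x)$ we have $|b-d^2/2|\le\Psi(D)$ and $\int q(b)\lesssim D$. For fixed $\chi\in C_c^\infty(0,3)$ and small $D$,
\begin{equation}\label{exact}
\Big|\int_{B_4(x)}\chi(d)\,q(b)+\int\big((n-1)\chi(d)+d\,\chi'(d)\big)\,d\ell_x\Big|\le\Psi(D)D .
\end{equation}
\end{lem}

\begin{proof}
The function $P=d^2/2-b$ is the Green potential of $\ell_x$, whose mass is $\lesssim D$ by \eqref{ell}. So $\int(P+|\nabla P|)\lesssim D$. Since $P$ is locally uniformly Lipschitz, $P\le\Psi(D)$ on $B_6(x)$. Testing $-\Delta P=\ell_x$ with $P$ times a cutoff gives $\int_{B_5}(P^2+|\nabla P|^2)\le\Psi(D)D$. Next,
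$$A:=|\nabla b|^2-2b=2P-2\ip{\nabla b}{\nabla P}-|\nabla P|^2,\qquad\Delta A=2q(b).$$
A cutoff with bounded Laplacian gives $\int_{B_4}q(b)\lesssim D$.

Regard $\chi$ as a radial function on $\R^n$, with radial variable $s$ and Laplacian $\Delta_0$, and evaluate radial functions at $s=\sqrt{2b}$. Then $\Delta\chi=\Delta_0\chi+O(|A|)$. Up to errors $\Psi(D)D$,
$$\int\chi\,q(b)=\frac12\int A\,\Delta_0\chi=\int P\,(n+1+s\partial_s)\Delta_0\chi=\int P\,\Delta\big((n-1)\chi+s\chi'\big).$$
Integrate by parts. Replacing $\sqrt{2b}$ by $d$ costs another $\Psi(D)D$.
\end{proof}

If $x,x'\in B$, then $z=(b_{x,r}-b_{x',r})/r$ is harmonic on $2B$, and the lemma gives
\begin{equation}\label{diff}
\theta(z,2B)\lesssim D(x,r)+D(x',r).
\end{equation}

\subsection{The Gauss--Bonnet vector field}
Let $v$ be a submersion to $\R^{n-2}$, and put $J=(\det G_v)^{1/2}$. For a local orthonormal frame $e_1,e_2$ of $\ker dv$, set
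$$W(e)=\nabla_ee-(\dv e)e,\qquad Z=J\big(W(e_1)+W(e_2)\big),\qquad\cK_v=\dv Z .$$

\begin{lem}\label{gb}
The field $Z$ depends only on $v$ and $e_1$, and $\cK_v$ depends only on $v$. Moreover,
$$\big|\cK_v-J\Ric(e_1,e_1)-J\Ric(e_2,e_2)\big|\lesssim J\,|G_v^{-1}|\,|\He v|^2 .$$
\end{lem}

\begin{proof}
Complete the frame by $e_a$, $a\ge3$. Put $\Pi=|G_v^{-1}|^{1/2}|\He v|$ and $\alpha=\ip{\nabla e_1}{e_2}$. For $i\le2$ we have $\ip{\nabla e_i}{e_a}=O(\Pi)$, and
$$H_i:=\sum_a\ip{\nabla_{e_a}e_i}{e_a}=-e_i(\ln J).$$
Thus $\dv e_1=\alpha(e_2)+H_1$ and $\dv e_2=-\alpha(e_1)+H_2$. This gives
\begin{equation}\label{Z}
Z/J=2\big(\alpha(e_1)e_2-\alpha(e_2)e_1\big)+O(\Pi),
\end{equation}
where the last term does not depend on the frame. Changing the sign of $e_2$ does not change $Z$. Rotating the frame by an angle $\psi$ adds $\pm2*(d\psi\wedge dv_1\wedge\dots\wedge dv_{n-2})$, which is divergence free.

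Now use $\dv W(e)=\Ric(e,e)+\tr(\nabla e\circ\nabla e)-(\dv e)^2$. In the sum over $e_1,e_2$, the terms containing $\alpha(e_a)$ cancel, because $\ip{[e_1,e_2]}{e_a}=0$. The quadratic terms therefore add up to $2\alpha(e_1)H_2-2\alpha(e_2)H_1+O(\Pi^2)$. By \eqref{Z}, this cancels $\ip{\nabla\ln J}{Z/J}$ up to $O(\Pi^2)$.
\end{proof}

\section{The proof of Theorem \ref{main} on the regular set}

In this section $B_4(p)$ is $\e$-flat, $u:B_4(p)\to\R^n$ is harmonic, and $\Theta>0$ satisfies
\begin{equation}\label{star}
\theta(u,B_4(p))\le\Theta\le\e,\qquad(|G_u-I|)_{B_4(p)}\le\e\sqrt\Theta .
\end{equation}
We write $\Psi=\Psi(\e)$. Balls have centres in $B_1(p)$ and dyadic radii $r\le1$. Define $h_B=G_{u_B}-I$ and $\theta(B)=\theta(u_B,B)$, and set
$$\theta^*(B_r(x))=\max\Big\{r\Theta,\ \max_{r\le s\le1}\frac rs\,\theta(B_s(x))\Big\},\qquad m(B)=\theta^*(B)\,r^{n-2}.$$
By Lemma \ref{trans}, $\theta^*\le\Psi$. Also $\theta^*$ is comparable on nearby balls of comparable radii.

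Call $B$ \emph{heavy} if $\theta(B)=\theta^*(B)$. If $B$ is not heavy, then $\theta^*(B)=\theta^*(2B)/2$. Very small balls are not heavy, since $\theta(B)=O(r^2)$ on a given smooth manifold.

Let $L=L(n)\ge2^{10}$ be a power of $2$, to be fixed in Lemma \ref{bianchi}. Call $B$ \emph{admissible} if $B=B_r(x)$ with $d(x,p)+L^2r\le1$. The main lemma of this section is the following.

\begin{lem}\label{reg}
For every admissible $B$ and every test function $\varphi$ on $B$,
\begin{equation}\label{H}
|\mu(\varphi)-\nu_{u_B}(\varphi)|\le\Psi\,m(B).
\end{equation}
\end{lem}

Every almost flat ball carries a map satisfying \eqref{star}. So a covering argument gives
\begin{equation}\label{epsreg}
\mu(B)\le\Psi(\e)r^{n-2}\qquad\text{whenever $4B$ is $\e$-flat.}
\end{equation}
The proof of Lemma \ref{reg} needs four preparations.

\begin{lem}\label{weak}
Put $p_*=2n/(n+2)$. For every $B$,
\begin{equation}\label{small}
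r\,(|\He u_B|^{p_*})_B^{1/p_*}+(|h_B|^2)_B^{1/2}\le\Psi\,\theta^*(B)^{1/2}.
\end{equation}
Suppose that $r\le1/2$, and that $(v,w)\in\R^{n-2}\times\R^2$ is an orthogonal transform of $u_B$. Then every test function $\varphi$ on $B$ satisfies
\begin{equation}\label{flux}
\Big|\int\varphi\,\cK_v-\nu_w(\varphi)\Big|\le\Psi\,m(B).
\end{equation}
\end{lem}

\begin{proof}
Write $h=h_B$ and $\theta^*=\theta^*(B)$, and let $K$ be large. If $Kr\le1$, apply \eqref{green} on $KB$, using $\theta(KB)\le K\theta^*$. Otherwise apply it on $B_4(p)$, using \eqref{star} and $\Theta\le K\theta^*$. The gradient estimate for $G^0$ gives
$$r(|\nabla h|)_B\le\big(CK^{-1/2}+C_K\e+C_K\sqrt{\theta^*}\big)\sqrt{\theta^*}.$$
We have $|\He u_B|\lesssim|\nabla h|$ where $|h|\le1/2$. The rest of $B$ has relative volume $\lesssim\theta^*$. Hence $r(|\He u_B|)_B\le\Psi\sqrt{\theta^*}$. Interpolation with the $L^2$ bound and the Sobolev--Poincar\'e inequality give \eqref{small}.

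Take the Gram--Schmidt frame, and write $e_i=\nabla w_i+E_i$. Then $|E_i|+|J-1|\lesssim|h|$ and $|\nabla e_i|\lesssim\lambda^{-1/2}|\He u_B|$. Since $\Delta w_i=0$,
$$W(e_i)=\tfrac12\nabla|\nabla w_i|^2+\big([\nabla w_i,E_i]-(\dv E_i)\nabla w_i\big)+2\nabla_{E_i}\nabla w_i+W(E_i).$$
The field in parentheses is divergence free. So the left side of \eqref{flux} is $\lesssim r^{-1}\int_B|h|\lambda^{-1/2}|\He u_B|$. Now apply \eqref{neg} and \eqref{small}.
\end{proof}

\begin{lem}\label{bianchi}
Let $B$ be admissible.
\begin{enumerate}
\item[(a)] Let $\gamma\in(0,1)$, and let $\e$ be small in terms of $\gamma$. The points of $4B$ that $u_B$ maps within $\gamma r$ of a given affine $(n-3)$-plane have $\nu_{u_B}$-measure $\lesssim\gamma\,m(B)$.
\item[(b)] Let $z:LB\to\R^k$ be harmonic and normalized, with $\theta(z,LB)\le a\theta^*(B)$ and $a\le1$. Then there is a matrix $\xi$ with $|\xi\xi^T-I|\le\Psi$ such that $\theta(\xi u_B,\frac L4B)\lesssim(a+\Psi)\theta^*(B)$.
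\item[(c)] If $B$ is heavy and $\e$ is small, there is no such $z$ with $k=n-1$ and $a\le c(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale so that $r=1$. Write $u,h,\theta^*$ for $u_B,h_B,\theta^*(B)$.

For (b), choose $\xi$ so that $z'=z-\xi u$ satisfies $(\ip{\nabla z'}{\nabla u})_{LB/2}=0$. By \eqref{small} and the Sobolev--Poincar\'e inequality, the mean square of $\ip{\nabla z'}{\nabla u}$ is $\lesssim(a+\Psi)\theta^*$. Pointwise, $|\nabla z'|\lesssim|\ip{\nabla z'}{\nabla u}|+|h|$. Now (b) follows from \eqref{cacc}.

Since $\Delta u=0$, summing over $b$ gives
$$\ip{\nabla u_b}{\nabla h_{ab}}-\tfrac12\ip{\nabla u_a}{\nabla\tr h}=\He u_a(\nabla u_b,\nabla u_b)=O(|h||\He u|).$$
Hence, for smooth compactly supported $\phi$,
\begin{equation}\label{gauge}
\Big|\int\partial_b\phi(u)h_{ab}-\tfrac12\partial_a\phi(u)\tr h\Big|\le C_\phi\int|h|(|h|+|\He u|).
\end{equation}

Consider a sequence with $\e\to0$. The push-forwards of $N_u\,d\vol/\theta^*$ by $u$ subconverge on the Euclidean ball $B_L$ to a nonnegative matrix measure $S$. Its trace $\tau$ satisfies $\tau(B_s)\le Cs^{n-1}$ for $s\ge1$, with $C$ independent of $L$. Use $2N_u=\Delta h$, apply \eqref{gauge} to $\Delta_0\phi$, and use \eqref{small}. We obtain the Bianchi identity
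$$\dv S=\tfrac12\nabla\tau .$$

Test this identity with $\phi(|y|)y$, where $\phi'\le0$. It gives $\int((n-2)\phi+|y|\phi')\,d\tau\le0$. The same holds about any centre, so $s^{2-n}\tau(B_s(y))$ is nondecreasing in $s$. Covering the neighbourhood of the plane by $C\gamma^{3-n}$ balls of radius $\gamma$ proves (a).

If (c) fails, we may also let $a\to0$. By (b), $S=\tau\,e\otimes e$ on $B_{L/4}$ for a constant unit vector $e$. The Bianchi identity then forces $\nabla\tau=0$ there. Heaviness gives $1\le\tau(\bar B_1)\le CL^{-n}L^{n-1}$, which is false for large $L$.
\end{proof}

We prove Lemma \ref{reg} by induction on the radius. Fix a small $\eta_0=\eta_0(n)$. Let ${\rm H}(r_0)$ be the statement that \eqref{H} holds for $r\le r_0$, with $\eta_0$ in place of $\Psi$. This is true for very small $r_0$, since the left side is $O(r^n)$ and $m(B)\ge\Theta r^{n-1}$.

In the next two lemmas we assume ${\rm H}(r_0)$, and $B$ is admissible with $r\le2r_0$. By covering, $\mu(B')\lesssim m(B')$ for all $B'\subset4B$. If $B'$ is also heavy and has radius at most $r/8$, then $\mu(2B')\ge\frac34m(B')$.

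Define
$$\sigma(B')=\inf\{\theta(z,LB'):\ z:LB'\to\R^{n-2}\text{ is harmonic and normalized}\},$$
$$U(x)=\sum_{s\le r/L^2}\sup\{\sigma(B_s(y)):\ B_s(y)\text{ is heavy},\ d(x,y)\le2Ls\},$$
where $\sup\emptyset=0$. The \emph{content} of a subset of $B$ is the infimum of $\sum m(B_i)$ over its covers by balls of radius at most $r$.

\begin{lem}\label{sum}
For $\eta>0$, the content of $\{x\in B:U(x)>\eta\}$ is at most $\Psi\eta^{-1}\mu(2B)$.
\end{lem}

\begin{proof}
Let $B'$ be a heavy ball of radius $s$ that occurs in $U$. Put $A=m(B')^{-1}\int_{2B'}D(\cdot,Ls)\,d\mu$. The part of $2B'$ where $D(\cdot,Ls)\le4A$ has $\mu$-measure at least $m(B')/2$.

By Lemma \ref{bianchi}(a) and ${\rm H}(r_0)$, the $\gamma s$-neighbourhood of an $(n-3)$-plane carries at most $C(\gamma+\eta_0/\gamma)m(B')$ of this measure. Choose $\gamma$, and then $\eta_0$, so that this is less than $m(B')/4$. We can then pick $n-1$ points with $D\le4A$ whose images under $u_{B'}$ are uniformly affinely independent. By Lemma \ref{cone}, the differences of their cone functions have a uniformly nondegenerate mean Gram matrix. So \eqref{diff} gives $\sigma(B')\lesssim A$.

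Set $A_s(x)=m(B_s(x))^{-1}\int_{B_{8Ls}(x)}D(\cdot,Ls)\,d\mu$. Since $\sum_sD(\cdot,Ls)\le\Psi$ and $\mu\lesssim m$, Fubini's theorem gives
$$\int_{\frac32B}\ \sum_{s\le r/L^2}A_s\,d\mu\le\Psi\mu(2B).$$
If $U(x)>\eta$, take a smallest heavy ball $B'$ occurring in $U(x)$. Then $x\in4LB'$, and $\sum A_s\gtrsim\eta$ on $2B'$. Apply Vitali's lemma to the balls $4LB'$, and use $m(B')\lesssim\mu(2B')$.
\end{proof}

\begin{lem}\label{KR}
Let $\eta$ be small, and let $\e$ be small in terms of $\eta$. Let $v$ be a linear image of $u$ in $\R^{n-2}$, normalized on $4B$. Then every test function $\varphi$ on $B$ satisfies
\begin{equation}\label{KReq}
\Big|\int\varphi\,\cK_v-\mu(\varphi)\Big|\lesssim\mathcal E:=\eta\,\mu(2B)+\eta^{-4}\nu_v(4B).
\end{equation}
\end{lem}

\begin{proof}
We claim that $\{x\in B:|G_v-I|\ge C\eta\}$ has content $\lesssim\mathcal E$. If $\theta(v,4B)\ge\eta^4\theta^*(B)$, then $B$ itself is a suitable cover. Assume the opposite. By Lemma \ref{sum}, we need only consider points of $E=\{x\in B:U(x)\le\eta\}$.

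A \emph{triple} $(B',z,a)$ consists of a ball of radius $r'$, a harmonic map $z:4B'\to\R^{n-2}$ normalized on $4B'$, and a number $a>0$ with $\theta(z,4B')\le a\theta^*(B')$. Generation $0$ is $(B,v,\eta^4)$. A triple of generation $i$ is discarded if $\sqrt a>2^{-i}\eta$. Otherwise it has children, which we now construct. The constant $K=K(n)$ will be large.

For $x\in E\cap B'$, let $s_x$ be the largest $s\le r'/L^2$ such that one of the following holds:
\begin{itemize}
\item[(I)] $B_s(x)$ is heavy and $\sigma(B_s(x))<K^{-1}a\,\theta^*(B_s(x))$;
\item[(II)] $\theta(z,B_{Ls}(x))>Ka\,\theta^*(B_s(x))$.
\end{itemize}
Put $s_x=0$ if there is no such $s$. For $s\ge s_x$ we have $\theta(z,B_{Ls}(x))\lesssim Ka\,\theta^*(B_s(x))$. Recall that $\theta^*$ halves at each scale that is not heavy. So \eqref{drift} gives, for $s_x\le t\le r'$,
\begin{equation}\label{step}
|(G_z)_{B_t(x)}-I|\lesssim K\sqrt a+K^2\sum_{\substack{s_x<s\le r'/L^2\\B_s(x)\text{ heavy}}}\sigma(B_s(x))\lesssim K^2\eta .
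\end{equation}
Write $B_x=B_{s_x}(x)$.

\emph{Type I.} Select points with the $2B_x$ disjoint, such that the balls $4B_x$ cover all points of this type. Then $\sum m(B_x)\lesssim\mu(2B')$. Let $z'$ be a map witnessing (I). The child is $(4B_x,z'_{16B_x},Ca/K)$.

Write $z=Az'+z''$, with $\nabla z''$ orthogonal to $\nabla z'$ in $L^2(LB_x)$. Append a normalized component of $z''$ to $z'$ and apply Lemma \ref{bianchi}(c). This shows that $(|\nabla z''|^2)_{LB_x}\lesssim Ka$. Hence
\begin{equation}\label{angle}
|\nabla z''|\lesssim\sqrt{Ka}\ \text{ on }4B_x,\qquad AA^T=(G_z)_{LB_x}+O(Ka).
\end{equation}

\emph{Type II.} Select points with the $LB_x$ disjoint, such that the balls $2LB_x$ cover all points of this type. Then $\sum m(B_x)\lesssim\nu_z(4B')/(Ka)$. The child is $(2LB_x,z_{8LB_x},CKa)$.

Give each triple the weight $\sqrt a\,m(B')$. The total weight of its children is
$$\lesssim K^{-1/2}\sqrt a\,\big(\mu(2B')+\nu_z(4B')/a\big)\lesssim K^{-1/2}\sqrt a\,m(B').$$
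Choose $K$ so that this is at most a quarter of the parent's weight. Use the first of these bounds for generation $0$. Then generation $i\ge1$ has total weight $\lesssim4^{-i}\eta\,\mathcal E$. So the discarded balls satisfy $\sum m\lesssim\mathcal E$.

Let $x\in E$ lie in no discarded ball. Follow a chain of triples containing $x$ until $s_x=0$. The chain is finite, because very small balls produce only children of type II, and these increase $a$. By \eqref{step} and \eqref{angle}, each step changes the singular values of $dz(x)$ by at most $C\sqrt a$ plus $C$ times a partial sum of $U(x)$. Different steps use disjoint ranges of scales. Hence $|G_v(x)-I|\lesssim\eta$, which proves the claim.

Cover the compact set $\operatorname{supp}\varphi\cap\{|G_v-I|\ge C\eta\}$ by finitely many balls $B_i$ that nearly realize its content. Let $\varphi_i$ be the ordered partition of cutoffs that equal $1$ on $B_i$ and are supported in $2B_i$. We have $\cK_{Tv}=|\det T|\cK_v$ for constant $T$, and $\nabla v$ is bounded. So \eqref{flux} gives
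$$\Big|\int\varphi\varphi_i\cK_v\Big|+|\mu(\varphi\varphi_i)|\lesssim m(B_i).$$
Where $\varphi(1-\sum\varphi_i)\ne0$, Lemma \ref{gb} gives $|\cK_v-R|\lesssim\eta R+\tr N_v$. Adding these estimates proves \eqref{KReq}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
Assume ${\rm H}(r_0)$ and $r\le2r_0$. Fix a small $\eta$, and let $\e$ be small in terms of $\eta$. We show that the left side of \eqref{H} is $\lesssim\eta\,m(B)$. This gives both ${\rm H}(2r_0)$ and the lemma.

Call a heavy ball $B'$ \emph{planar} if $\sigma(B')<\eta^5\theta^*(B')$. Combine Lemma \ref{bianchi}(b) with \eqref{KReq} and \eqref{flux}. For a planar ball of radius at most $r/L^2$, and a test function $\psi$ on $8B'$, we get
\begin{equation}\label{planar}
|\mu(\psi)-\nu_{u_{B'}}(\psi)|\lesssim\eta\,m(B').
\end{equation}

Let $x\in B$ satisfy $U(x)\le\eta^7$. Let $s_x\le r/L^2$ be the largest radius of a planar ball centred at $x$, or $0$ if there is none. Then
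$$\sum_{s_x\le s\le r}\theta^*(B_s(x))\lesssim\theta^*(B)+\eta^{-5}U(x).$$
So \eqref{drift} gives $|(h_B)_{B_{s_x}(x)}|<\eta$. Hence $\operatorname{supp}\varphi\cap\{|h_B|\ge\eta\}$ has a finite cover by balls of two kinds.
\begin{itemize}
\item Balls $4B_i$, where $B_i$ is planar, the $2B_i$ are disjoint, and $|(h_B)_{B_i}|<\eta$. For these, $\sum m(B_i)\lesssim\mu(2B)\lesssim m(B)$.
\item Balls given by Lemma \ref{sum}, with $\sum m\le\Psi\eta^{-7}m(B)$.
\end{itemize}
Take the ordered partition $\varphi_i$ for this cover. By \eqref{planar}, the functions $\varphi\varphi_i$ contribute $\lesssim\eta\,m(B)$ in total.

On the remaining set $|h_B|<\eta$, and there $|R-\tr N_{u_B}|\lesssim\eta R+|\nabla h_B|^2$. Test each entry of $\Delta h_B=2N_{u_B}$ with its truncation at height $\eta$, multiplied by a cutoff. This gives
$$\int_{B\cap\{|h_B|<\eta\}}|\nabla h_B|^2\lesssim\eta\,\nu_{u_B}(2B)+r^{-1}\int_{2B}|h_B||\nabla h_B|\lesssim(\eta+\Psi)m(B),$$
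and the proof is complete.
\end{proof}

The term $r\Theta$ in $\theta^*$ is too large to detect the absolutely continuous part of $\mu$. We reduce it by changing the chart.

\begin{lem}\label{improve}
There are constants $\gamma\in(0,1)$ and $C$, depending only on $n$, such that every small $\e$ admits an $\e'>0$ with the following property. Suppose that \eqref{star} holds, that $\Theta\le\e'$, and that $B_4(p)$ is $\e'$-flat. Then \eqref{star} holds on $B_{4\gamma}(p)$ for some harmonic map $u'$, with $\Theta'=\gamma^3\Theta+C\mu(B_1(p))$.
\end{lem}

\begin{proof}
Fix $\e$, assume $u(p)=0$, and take a sequence with $\e'\to0$. By \eqref{green}, $(G_u-I)/(\e\sqrt\Theta)$ subconverges in $L^1_{\rm loc}$ to a harmonic matrix $h^0$. It is bounded by $C(n)$ on $B_2$. By \eqref{gauge}, $\partial_bh^0_{ab}=\frac12\partial_a\tr h^0$.

Choose a polynomial map $P$ of degree at most two such that $\partial_aP_b+\partial_bP_a$ is the first-order Taylor polynomial of $h^0_{ab}$. The last identity says that $\Delta_0P=0$. Hence $\|\Delta(P\circ u)\|_{L^2(B_2)}\lesssim\sqrt\Theta$.

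Let $u'$ be the harmonic replacement on $B_2(p)$ of $u-\e\sqrt\Theta\,P\circ u$. The replacement changes this map by $O(\Theta)$ in $H^1$. So, for small $\gamma$,
$$(|G_{u'}-I|)_{B_{4\gamma}}\le(C\gamma^2+o(1))\e\sqrt\Theta\le\e\sqrt{\gamma^3\Theta}.$$
By \eqref{cacc} and Lemma \ref{reg},
$$\theta(u',B_{4\gamma})\le C_\gamma\big(\mu(B_1)+\Psi(\e)\Theta\big)\le\Theta'.$$
Finally, $\Theta'\le\e$ by \eqref{epsreg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By \eqref{epsreg}, the $\mu_j$ are locally bounded near $X\setminus\cS$. Let $\mu$ and $\mu'$ be limits there for two approximating sequences, and put $\bar\mu=\mu+\mu'+\cH^n$.

Fix $x\notin\cS$ and a small $\e$. Start at a very small radius $r_0$, and iterate Lemma \ref{improve} on $M_j$ at the radii $r_k=\gamma^kr_0$. Its hypotheses persist by \eqref{epsreg}. Letting $j\to\infty$ gives harmonic charts $u_k$ on $X$, with parameters
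$$\Theta_k\lesssim\gamma^{3k}\Theta_0+\sum_{i<k}\gamma^{3(k-i)}r_i^{2-n}\mu(\bar B_{r_i}(x)).$$
Approximate $u_k$ by harmonic maps on the second sequence. Along both sequences the Gram matrices converge strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. So along both, the measures $\nu$ converge to $\frac12\Delta\tr G_{u_k}$. In particular, \eqref{star} holds on the second sequence too, on a smaller ball and up to constants. Lemma \ref{reg} now gives
$$|(\mu-\mu')(\varphi)|\le\Psi(\e)\Theta_kr_k^{n-2}$$
for test functions $\varphi$ on $B_{cr_k}(x)$, where $c=c(n)$.

Fix $k_0$ with $10\gamma^{k_0}<c$. The sequence $\bar\mu(\bar B_{r_i}(x))\,r_i^{-n-1/2}$ tends to infinity. So for infinitely many $k$, its term of index $k+k_0$ exceeds all earlier terms. For large such $k$ we have $\Theta_kr_k^{n-2}\lesssim\bar\mu(\bar B_{r_{k+k_0}}(x))$.

Thus every regular point is the centre of arbitrarily small closed balls $B$ such that $|(\mu-\mu')(\varphi)|\le\Psi(\e)\bar\mu(B)$ for all test functions $\varphi$ on $10B$. Let $E\subset X\setminus\cS$ be compact, and let $O\supset E$ be open. Choose finitely many disjoint balls of this kind, such that the $5B_i$ cover $E$ and $10B_i\subset O$. The sum $\chi$ of the corresponding ordered partition satisfies
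$$1_E\le\chi\le1_O,\qquad|(\mu-\mu')(\chi)|\le\Psi(\e)\bar\mu(O).$$
Shrinking $O$ and letting $\e\to0$ gives $\mu(E)=\mu'(E)$.
\end{proof}

\section{The proof of Theorem \ref{main} on the singular set, and its consequences}

We use downward induction on the density. Let ${\rm P}(\beta_0)$ be the statement that, for every sequence, the $\mu_j$ are locally bounded on the open set $\{\beta>\beta_0\}$. By rescaling and compactness, it implies locally uniform bounds $\mu_j(B_r)\le\Lambda r^{n-2}$ on that set. So any limit has the form $\vartheta\,\cH^{n-2}$ on $\cS\cap\{\beta>\beta_0\}$. Let $\fd(\beta_0)\in[0,\infty]$ be the least number $\fd$ such that, for all sequences,
$$(1-\fd)F_-(\beta)\le\vartheta\le(1+\fd)F_+(\beta)\quad\text{almost everywhere on that set.}$$

\begin{lem}\label{neck}
Let $\mathcal I\subset(0,1)$ be compact, and let $\delta$ be small in terms of $n$ and $\mathcal I$. Suppose that $\beta\in\mathcal I$, that $\beta\le\beta_0\le\beta+\delta$, and that ${\rm P}(\beta_0)$ holds. Let $M_j\to Y_\beta$, with $\Ric\ge0$ and $\mu_j(B_r(x))\le\Lambda_jr^{n-2}$ on sets exhausting the limit.
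\begin{enumerate}
\item[(a)] If $\Lambda_j\to\infty$, every limit of $\mu_j/\Lambda_j$ is at most $\Psi(\delta)\cH^{n-2}$ on the axis.
\item[(b)] If $\Lambda_j\le C(n,\mathcal I)$ and $\fd=\fd(\beta_0)\le1$, the density on the axis of every limit of $\mu_j$ lies between
$$(1-\fd)F_-(\beta)-\delta\Psi(\delta)\quad\text{and}\quad(1+\fd)F_+(\beta)+\delta\Psi(\delta).$$
\end{enumerate}
Here $\Psi$ depends only on $n$ and $\mathcal I$.
\end{lem}

\begin{proof}
The limits vanish off the axis, by \eqref{epsreg}. We write $\Psi=\Psi(\delta)$, and $o(1)$ refers to $j\to\infty$. There is a further parameter $\eta>0$. A quantity is \emph{negligible} if $\limsup_{\eta\to0}\limsup_{j\to\infty}$ of its absolute value is at most $\delta\Psi$. Let $L=L(n)$ be large, and let $\rho$ denote the distance to the axis of a cone.

\smallskip\noindent\emph{Step 1: Stopping cubes.}
Let $v=v_j$ be harmonic maps that converge to the projection onto the axis. On bounded sets we have $\nu_v\to0$ and $V\ge\beta-o(1)$. By \eqref{green}, we also have $G_v\le(1+o(1))I$. Put
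$$\mathsf r(x)=\inf\{s:V(x,s)\le(1+\beta)/2\}.$$
For $y\in\R^{n-2}$, choose measurably a point $x(y)$ that minimizes $\mathsf r$ on $v^{-1}(y)\cap\bar B_{R_j}(p_j)$. Here $R_j\to\infty$ slowly.

We need one observation. Suppose that rescalings of $M_j$ converge to $\R^{n-2}\times\Sigma$, and that $v$ converges to an invertible linear map of the first factor. Then the fibres of $v$ converge to the fibres of the limit map. Indeed, near any regular point, a normalization of $v$ is part of a splitting map to $\R^n$. That map is open by Lemma \ref{trans} and is a Gromov--Hausdorff approximation, so it covers a ball.

In particular, if $x(y)$ lies well inside a ball close to $Y_{\beta'}$, with $\beta'\in[\beta,\beta+2\delta]$, and $v$ is close to such a map there, then $x(y)$ is close to the axis.

Consider dyadic cubes $Q\subset Q_0=[0,1]^{n-2}$, with side $s=s_Q$ and centre $y_Q$. Put
$$B_Q=B_s(x(y_Q)),\qquad G_Q=(G_v)_{B_Q},\qquad\theta_Q=\theta(v,16LB_Q).$$
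Let $\tau_j\to0$ slowly. Call $Q$ \emph{good} if it and all its ancestors satisfy:
\begin{itemize}
\item[(g1)] $V(x(y),s)\le\beta+2\delta$ whenever $|y-y_Q|\le Ls$;
\item[(g2)] $\theta_Q\le\tau_j$ and $|G_Q-I|\le\sqrt\delta$.
\end{itemize}
Cubes of any fixed size are good for large $j$. For fixed $j$, very small cubes are not good.

Call $Q$ \emph{$\tau$-conical}, with angle $\beta'\in[\beta,\beta+2\delta]$, if $|G_Q-I|\le1/10$ and the following hold up to an error $\tau s$:
\begin{itemize}
\item $\tau^{-1}B_Q$ is a ball centred on the axis of $Y_{\beta'}$;
\item $G_Q^{-1/2}(v-y_Q)$ is the projection onto the axis;
\item $x(y)$ lies on the axis whenever $|y-y_Q|\le s/(2\tau)$.
\end{itemize}
Good cubes and their children are $\Psi$-conical. The first two properties follow from (g1) and (g2) by compactness. The third follows from the observation above, by induction from parent to child.

Suppose that a cube $Q'$ has a good parent and violates (g1). Apply the pigeonhole principle to the monotone function $V(x(y_{Q'}),\cdot)$. For large $j$, it shows that $Q'$ has an $\eta$-conical strict ancestor of side at most $L_\eta s_{Q'}$, where $L_\eta$ does not depend on $j$. Call every such ancestor \emph{pinched}.

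The \emph{stopping cubes} $Q_i$, $i\ge1$, are the maximal cubes that are pinched or not good. They form a finite partition of $Q_0$. Those that are not pinched violate (g2), and we call them \emph{bad}. A pinched $Q_i$ has an angle $\beta_i$, and we put $J_i=(\det G_{Q_i})^{1/2}$. Let $\cT$ be the family of good cubes that are not strictly contained in a stopping cube.

\smallskip\noindent\emph{Step 2: Bad cubes are rare.}
Let $Q\in\cT$ and $|y-y_Q|\le Ls$. Write $b_y=b_{x(y),8Ls}$ and $D_y=D(x(y),8Ls)$. Let $A_Q$ be the mean of $D_y$ over these $y$. By (g1),
\begin{equation}\label{carl}
\sum_{Q\in\cT,\ Q\subset Q'}A_Q|Q|\lesssim\delta|Q'|\qquad\text{for every }Q'.
\end{equation}
Put
$$T_Q=\{x\in4LB_Q:\mathsf r(x)\le\delta s\},\qquad E_Q=s^{2-n}\nu_v(4LB_Q\setminus T_Q).$$
On $4LB_Q\setminus T_Q$ we have $\delta s<\mathsf r\lesssim s$ and $|v-y_Q|\lesssim s$. So these sets have overlap at most $C_\delta$, and $\sum_\cT E_Q|Q|=o(1)$.

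For $y,y'$ as above, put $z=(b_y-b_{y'})/s$ and $\xi=(y'-y)/s$. We claim that
\begin{equation}\label{tube}
\int_{T_Q}|N_z-N_v(\xi,\xi)|\le\Psi\,(D_y+D_{y'}+\theta_Q)s^{n-2}.
\end{equation}
Write $z=\xi'\cdot v+z'$, with $\nabla z'$ orthogonal to $\nabla v$ in $L^2(16LB_Q)$. Then $|\xi'-\xi|\le\Psi$. Since $Y_\beta$ does not split off $\R^{n-1}$, compactness and \eqref{diff} give
$$(|\nabla z'|^2)_{16LB_Q}\lesssim\theta(z',16LB_Q)\lesssim D_y+D_{y'}+\theta_Q .$$
The set $T_Q$ lies within $\Psi s$ of the axis. So there is a logarithmic cutoff $\zeta$, equal to $1$ on $T_Q$ and supported in $8LB_Q$, with $\int|\nabla\zeta|^2\le\Psi s^{n-2}$. Apply \eqref{cacc} to $z'$. The Cauchy--Schwarz inequality then gives \eqref{tube}.

Averaging \eqref{tube} over $y$ and $y'$ gives $\theta(v,4LB_Q)\lesssim A_Q+E_Q+\Psi\theta_Q$. Sum this along a chain of cubes, and absorb the last term using ancestors three generations up. We obtain
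$$\sum_{y\in Q\in\cT}\theta_Q\lesssim\sum_{y\in Q\in\cT}(A_Q+E_Q)+o(1).$$

If a bad cube violates the second part of (g2), then \eqref{drift} shows that this sum is $\gtrsim\sqrt\delta$ on it. The measure of such cubes is controlled by \eqref{carl} and the John--Nirenberg inequality for Carleson sums. The cubes that violate the first part of (g2) have total measure $o(1)$, by the maximal inequality for $v_*\nu_v$. Hence
\begin{equation}\label{rare}
\sum_\cT\theta_Q|Q|\lesssim\delta,\qquad\sum_{\rm bad}|Q_i|\lesssim e^{-c/\sqrt\delta}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: The sharp bound for the Jacobian.}
We show that, up to a negligible error,
\begin{equation}\label{jac}
\sum_{\rm pinched}(J_i^{-1}-1)|Q_i|\le\frac1\beta\sum_{\rm pinched}(\beta_i-\beta)|Q_i| .
\end{equation}
Let $\zeta_0$ increase smoothly from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$. Put
$$\chi_s(d)=d^{-n}\big(\zeta_0(d/s)-\zeta_0(d/2s)\big).$$
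Let $t(y)$ be the side of the smallest cube of $\cT$ that contains $y$. We compare the two sums
\begin{align*}
I_1&=\sum_{Q\in\cT}\int_Qdy\int_{T_Q}\chi_s(|y-v|)\frac{|y-v|^2}{n-2}\,d\nu_v,\\
I_2&=\sum_{Q\in\cT}\int_Qdy\int_{T_Q}\chi_s(|y-v|)\,q(b_y)\,d\vol .
\end{align*}
On $T_Q$, the quantities $|y-v|$ and $d=d(x(y),\cdot)$ differ by at most $\Psi s$. By \eqref{carl} and \eqref{rare}, exchanging them changes $I_1$ and $I_2$ negligibly.

First we relate $I_1$ to the Jacobian. Let $\Gamma_y$ be the Green function of a large fixed ball, with its pole averaged over $B_{t(y)}(x(y))$. By \eqref{green},
$$\tfrac12\tr\big(I-(G_v)_{B_{t(y)}(x(y))}\big)=\int\Gamma_y\,d\nu_v+o(1).$$
By (g2), the region outside $t(y)/\delta\le d\le\delta$ contributes $o(1)$. Inside this region,
$$\Gamma_y=\frac{(1+O(\Psi))\,d^{2-n}}{(n-2)n\omega_n\beta}.$$
Indeed, any rescaled limit as $\delta\to0$ is a fundamental solution on $Y_\beta$, with pole on the axis and bounded by $Cd^{2-n}$. Since $G_v\le(1+o(1))I$, we also have
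$$J_i^{-1}-1=(1+O(\Psi))\tfrac12\tr(I-G_{Q_i})+o(1).$$
By Step 2, the left side of \eqref{jac} therefore equals $I_1/(n\omega_n\beta)$ up to a negligible error.

Next we bound $I_2$. Write $\sum_{t(y)\le s\le1}\chi_s=d^{-n}\zeta(d)$, and sum \eqref{exact} over these scales. Up to $\delta\Psi$, the result is
$$\int d^{-n}\big(\zeta(d)-d\,\zeta'(d)\big)\,d\ell_{x(y)} .$$
We have $\zeta'\ge0$ on $[0,1]$, and the range $d\ge1$ contributes $o(1)$. By \eqref{ell}, the integral is at most $n\omega_n(V(x(y),t(y)/2)-\beta)+o(1)$. On a pinched stopping cube this volume ratio is $\beta_i+O(\Psi(\eta))$. Hence, up to a negligible error,
$$I_2\le n\omega_n\sum_{\rm pinched}(\beta_i-\beta)|Q_i| .$$

Finally we show that $I_1\le I_2$ up to a negligible error. Consider the cubes $Q\in\cT$ that lie within $4s$ of a dyadic cube of the same size not in $\cT$. Each lies within $Cs$ of $\partial Q_0$, or of the boundary of a stopping cube of side at least $s$. So they satisfy $\sum|Q|\lesssim1$, and they contribute $O(\tau_j)$ to $I_1$.

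For each remaining pair $(x,s)$, all $y$ with $|y-v(x)|\le2s$ occur in both sums. Write $\chi_y=\chi_s(|y-v(x)|)$. A second moment dominates the variance, so at $x$,
$$\int\chi_y\,q(b_y)\,dy\ge\frac1{2\int\chi_y\,dy}\iint\chi_y\chi_{y'}N_{b_y-b_{y'}}\,dy\,dy' .$$
By \eqref{tube}, \eqref{carl} and \eqref{rare}, replacing $N_{b_y-b_{y'}}$ by $N_v(y'-y,y'-y)$ has a negligible total effect. By rotational symmetry the right side then becomes $\frac{\tr N_v}{n-2}\int\chi_y|y-v(x)|^2dy$. This is the integrand of $I_1$, so \eqref{jac} is proved.

\smallskip\noindent\emph{Step 4: Curvature outside the stopping cubes.}
Fix a small $c_0=c_0(n,\mathcal I)$. For each $c_0$-conical cube $Q$, define on $4LB_Q$
$$f_Q=b_{y_Q}-\tfrac12|G_Q^{-1/2}(v-y_Q)|^2 .$$
This function approximates $\rho^2/2$. Let $\zeta_Q$ be a fixed smooth cutoff in the variables $(v-y_Q)/s$ and $f_Q/s^2$. We take it equal to $1$ where $v\in Q$ and $\sqrt{2f_Q}/s\in[\frac34,3]$, and supported where $v\in2Q$ and $\sqrt{2f_Q}/s\in[\frac12,4]$. On its support $\mathsf r$ is comparable to $s$, so the supports have bounded overlap. Put
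$$\Omega=\Big\{\sum\zeta_Q>\tfrac12\Big\},\qquad f=\frac{\sum\zeta_Qf_Q}{\sum\zeta_Q}.$$

Near a point of $\Omega\cap\operatorname{supp}\zeta_Q$ we have $|f-\rho^2/2|\le\Psi(c_0)s^2$. Both $|\Delta f|$ and the mean square of $\He f$ are bounded there. So Lemma \ref{trans} applies to a normalization of $(v,f)$ on balls of radius $cs$.

Let $e_1$ be the unit vector along the fibrewise gradient of $f$. It is defined throughout $\Omega$. Let $Z$ be the corresponding field, extended by zero. By \eqref{neg}, the $L^{4/3}$ mean of $|Z|$ on these balls is $\lesssim1/s$.

Let $Q_i$ be pinched, with side $s$. Let $\varphi$ satisfy $\Lip\varphi\le C_\delta/s$, and let it be supported in $\{v\in2Q_i\cap Q_0,\ f_{Q_i}\le2s^2\}$. We claim that, for fixed $\delta$,
\begin{equation}\label{coneflux}
\Big|\int\ip{\nabla\varphi}Z-4\pi\beta_i\int\varphi(x(y))\,dy\Big|\le\Psi(\eta)|Q_i| .
\end{equation}
By the bound on $Z$, the region $\rho\le\gamma s$ contributes at most $C_\delta\gamma|Q_i|$. On the rest, let $\eta\to0$ and rescale. Each $\He f_Q$ approaches the restriction of $g$ to $\ker dv$ in $L^2$. Overlapping $f_Q$ approach each other uniformly and in $H^1$. So $\He f$ has the same limit as $\He f_Q$, and \eqref{Z} shows that $Z+J_i\nabla f/f\to0$ in $L^1$. On $Y_{\beta_i}$,
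$$-\int2\rho^{-1}\partial_\rho\varphi=4\pi\beta_i\int_{\rm axis}\varphi\,d\cH^{n-2},\qquad dy=J_i\,d\cH^{n-2}.$$
This proves \eqref{coneflux}. The same argument applies to $Q_0$, with angle $\beta$.

For each stopping cube, let $\psi_i$ be a product of two cutoffs on $4LB_{Q_i}$. The first equals $1$ for $v\in Q_i$ and vanishes for $v\notin(1+\delta^2)Q_i$. The second equals $1$ for $f_{Q_i}\le s^2/2$ and vanishes for $f_{Q_i}\ge2s^2$. Thus $\Lip\psi_i\lesssim\delta^{-2}/s$. Define $\psi_0$ likewise for $Q_0$, but with the first cutoff supported in $Q_0$ and equal to $1$ on $(1-\delta^2)Q_0$.

Let $\varphi_i$ be $\psi_0$ times the ordered partition of the $\psi_i$, $i\ge1$, and put $\psi=\psi_0-\sum\varphi_i$. Since the $Q_i$ partition $Q_0$,
\begin{equation}\label{count}
\sum_i\Big|\int\varphi_i(x(y))\,dy-|Q_i|\Big|\lesssim\delta^2 .
\end{equation}
If $\psi(x)>0$, follow the cubes containing $v(x)$ from $Q_0$ down to the stopping cube. One of them has $\zeta_Q(x)=1$. So $\psi$ has compact support in $\Omega$, and
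$$\int\psi\,\cK_v=-\int\ip{\nabla\psi_0}Z+\sum_i\int\ip{\nabla\varphi_i}Z .$$
A bad cube contributes $\lesssim\delta^{-2}|Q_i|$. By \eqref{rare}, \eqref{coneflux} and \eqref{count}, this integral equals $4\pi\sum_{\rm pinched}(\beta_i-\beta)|Q_i|$ up to a negligible error. In particular it is $O(\delta)$.

Cover $\operatorname{supp}\psi$, with bounded overlap, by balls $B$ whose radii $r_B$ are comparable to $\mathsf r$, with a small constant. On a large multiple of each $B$, the map $v$ is part of a harmonic $\Psi$-splitting to $\R^n$. Lemma \ref{KR} now holds without the inductive hypothesis. Apply it with parameter $\Psi$ and a partition of unity:
$$\Big|\int\psi\,\cK_v-\mu(\psi)\Big|\le\Psi\mu(\psi)+C\sum_Br_B\Lip(\psi|_{2B})\,\mu(2B)+o(1).$$

To bound the sum, consider the contribution of each cutoff $\psi_i$, $i\ge0$. The balls that meet its support have radius $\lesssim s_{Q_i}$. The number of them with radius about $r$ is $\lesssim(s_{Q_i}/r)^{n-2}$. By \eqref{epsreg}, those with $r\le\gamma s_{Q_i}$ contribute $\lesssim\gamma\delta^{-2}|Q_i|$, and all of them together contribute $\lesssim\delta^{-2}|Q_i|$. If $Q_i$ is pinched or $i=0$, the balls with $r>\gamma s_{Q_i}$ become flat as $\eta\to0$ and $j\to\infty$. So the sum is negligible, by \eqref{epsreg} and \eqref{rare}. Up to a negligible error, therefore,
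\begin{equation}\label{outside}
\mu(\psi)=4\pi\sum_{\rm pinched}(\beta_i-\beta)|Q_i| .
\end{equation}

\smallskip\noindent\emph{Step 5: Curvature inside the stopping cubes.}
Bad cubes contribute $\lesssim\Lambda_j(e^{-c/\sqrt\delta}+o(1))$ to $\mu(\psi_0)$.

Fix $\delta$ and $\eta$, and rescale any sequence of pinched cubes to unit size. By (g2), the manifolds subconverge to $\R^{n-2}\times\Sigma$. By \cite{LS}, $\Sigma$ is a nonnegatively curved Alexandrov surface. It has no boundary, and its volume ratios are at least $\beta$. So its curvature measure $\omega$ has mass at most $2\pi(1-\beta)$.

We claim that every point of $\Sigma$ has density greater than $\beta+\delta$. By the definition of a pinched cube, some points $x(y)$ converge to a point $x_\infty$ of density at least $\beta+2\delta$. Suppose that another point of $\Sigma$ has density at most $\beta+\delta$. By the observation in Step 1 and the minimality of $x(y)$, the rescaled values $\mathsf r(x(y))$ tend to $0$. So $x_\infty$ has density at most $(1+\beta)/2$. The two points then carry curvature at least $2\pi(\frac32(1-\beta)-\delta)$, which is too much.

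Thus ${\rm P}(\beta_0)$ applies to these limits, and $\mu(\varphi_i)\le C(\delta,\eta)|Q_i|$ for all pinched cubes when $j$ is large. Together with \eqref{outside}, this gives $\limsup\mu(\psi_0)/\Lambda_j\le\Psi$ if $\Lambda_j\to\infty$. We may translate and dilate $Q_0$ freely, so (a) follows.

For (b), recall that $\Sigma$ is a limit of smooth complete convex surfaces, and that curvature measures of such surfaces converge weakly \cite{Al}. By Theorem \ref{main}(i), the limit of the rescaled $\mu_j$ therefore equals $\cH^{n-2}\otimes2\omega$ on the regular set. On the singular set it is controlled by $\fd$.

As $\eta\to0$, $\omega$ approaches $2\pi(1-\beta_i)$ times a point mass. The function $t\mapsto F_+(1-t)$ is convex and vanishes at $0$, with slope $4\pi$ there. So it is superadditive and at least $4\pi t$. Using \eqref{count}, we obtain, up to negligible errors,
$$(1-\fd)\sum F_-(\beta_i)J_i^{-1}|Q_i|\le\sum\mu(\varphi_i)\le(1+\fd)\sum F_+(\beta_i)J_i^{-1}|Q_i| .$$
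Here and below the sums run over pinched cubes.

Add \eqref{outside}. Since $J_i\le1+o(1)$ and $F_-'=-4\pi$, we get $\mu(\psi_0)\ge(1-\fd)F_-(\beta)$ up to a negligible error. By \eqref{jac} and Taylor's formula, again up to a negligible error,
$$\mu(\psi_0)\le(1+\fd)\Big(F_+(\beta)+\Big[4\pi+F_+'(\beta)+\frac{F_+(\beta)}\beta\Big]\sum(\beta_i-\beta)|Q_i|\Big).$$
The square bracket vanishes. Translating and dilating $Q_0$ gives (b).
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
\emph{The mass bound.} By \eqref{epsreg}, ${\rm P}(\beta_0)$ holds for $\beta_0$ near $1$. We show that ${\rm P}(\beta_0)$ implies ${\rm P}(\beta_0-\delta)$, with $\delta$ uniform on compact subsets of $(0,1)$.

Suppose that the $\mu_j$ are unbounded near a point of density greater than $\beta_0-\delta$. Take balls $O_j$ of a fixed small radius about this point, on which all volume ratios exceed $\beta_0-\delta$. Let $\Lambda_j$ be the supremum of $r^{2-n}\mu_j(B)$ over $4B\subset O_j$. Each $\Lambda_j$ is finite, and $\Lambda_j\to\infty$ along a subsequence.

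Rescale a nearly maximizing ball to unit size. Then $\mu_j/\Lambda_j$ subconverges to a measure $\tilde\mu$ with $\tilde\mu(\bar B_1)\ge1/2$, and $\tilde\mu(B_r)\le r^{n-2}$ for small balls near $\bar B_1$. By ${\rm P}(\beta_0)$, it is carried by $\{\beta\le\beta_0\}$. At $\cH^{n-2}$-almost every point of this set, blow up and apply Lemma \ref{neck}(a) to a diagonal sequence. This shows that the upper $(n-2)$-density of $\tilde\mu$ is at most $\Psi(\delta)$. Theorem \ref{cjn} then gives $\tilde\mu(\bar B_1)\le C\Psi(\delta)$, a contradiction for small $\delta$.

So ${\rm P}(\beta_0)$ holds for all $\beta_0>0$. By compactness, $\mu_j(B_r)\le\Lambda r^{n-2}$, where $\Lambda$ depends only on $n$ and on a lower bound for the volume ratio.

\emph{The density.} Apply the density theorem for rectifiable sets \cite{Ki} to the sets $\{\beta\le1-1/k\}$, and use the differentiation of measures. For almost every $x\in\cS$, this gives
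$$\mu(B_r(x))/(\omega_{n-2}r^{n-2})\to\vartheta(x).$$
A diagonal sequence of rescalings then converges to $Y_{\beta(x)}$. Its limit measure gives mass $\vartheta(x)\omega_{n-2}r^{n-2}$ to each ball of radius $r$ about the base point. Lemma \ref{neck}(b) therefore gives
$$\fd(\beta_0-\delta)\le\fd(\beta_0)+\delta\Psi(\delta)\qquad\text{if }\fd(\beta_0)\le1,$$
uniformly on compact subsets of $(0,1)$. Iterate and let $\delta\to0$. We find that $\fd(\beta_0)\le\fd(\beta_1)$ whenever $\beta_0<\beta_1<1$ and $\fd(\beta_1)<1$.

It remains to show that $\fd(\beta_1)\to0$ as $\beta_1\to1$. Write the metric of $Y_\beta$ as $dy^2+d\rho^2+\beta^2\rho^2d\phi^2$, and take the harmonic chart $u=(y,\beta\rho^{1/\beta}e^{i\phi})$. Its harmonic approximations satisfy \eqref{star} with $\Theta=C(1-\beta)$ and $\e=C\sqrt{1-\beta}$.

The measure $\frac12\Delta\tr G_u=\Delta\rho^{2/\beta-2}$ gives the tube $\{\rho<s\}$ mass $4\pi(1-\beta)s^{2/\beta-2}$ per unit measure of the axis. Lemma \ref{reg}, with a test function depending only on the distance to the base point, now gives
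$$|\vartheta-4\pi(1-\beta)|\le(1-\beta)\Psi(1-\beta).$$
Hence $\fd\equiv0$, and (ii) is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Taking products with $\R^{n-3}$, we may assume that $n=3$. Like the collapsed examples of \cite{Xu}, ours are warped metrics. Let
$$g=d\rho^2+a(\rho)^2d\phi^2+w(\rho)^2dz^2,\qquad K=-a''/a .$$
The Ricci eigenvalues are
$$K-\frac{w''}w,\qquad K-\frac{a'w'}{aw},\qquad-\frac{(aw')'}{aw}.$$

For small $c>0$, solve $a''=-ca/(1+a^2)$ with $a(0)=0$ and $a'(0)=1$. The solution is odd and satisfies $a'^2=1-c\ln(1+a^2)$. Fix $\kappa\in[0,1]$ and put $w=(a'/\beta)^\kappa$. Then $g$ is smooth at $\rho=0$.

While $a'>0$ we have $K\ge0$, $w'\le0$ and $(aa'')'\le0$. The last inequality is equivalent to $a'''/a'\le K$. It gives both $(aw')'\le0$ and $w''/w\le\kappa K$. Hence $\Ric\ge0$.

Rescale so that $a'=\beta$ at $\rho=1$. As $c\to0$, the formula for $a'^2$ shows that $a\to\beta\rho$ and $w\to1$ smoothly on compact subsets of $(0,2]$. Interpolate on $1\le\rho\le2$ to the flat metric of $Y_\beta$. This gives complete metrics with $\Ric\ge-o(1)$. Since $1\le w\le1/\beta$ for $\rho\le1$, they converge to $Y_\beta$.

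Their curvature tends to $0$ away from the axis. The scalar curvature of $\{\rho\le1\}$, per unit of $z$, is
$$-4\pi\int_0^1\big(a''w+(aw')'\big)\,d\rho=4\pi\int_\beta^1(t/\beta)^\kappa\,dt+O(c).$$
As $\kappa$ goes from $0$ to $1$, the main term goes from $F_-(\beta)$ to $F_+(\beta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
If $\cH^{n-2}(\cS)=0$, every subsequential limit equals $\mu_X$. If $X$ is smooth, it satisfies $\Ric\ge-(n-1)$. The constant sequence then shows that $\mu_X=R_X\,d\vol$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
By the mass bound and Gromov compactness, $|\mu_j|(B_2(p_j))\le C(n,{\rm v})$. Now apply the lower bound in Theorem \ref{main}(ii).
\end{proof}

\end{document}
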